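\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cU{{\mathcal U}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\IC}{IC}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\title{Smooth Fano varieties with maximal pseudoindex for their Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex smooth Fano $n$-fold whose $k$-th Betti number differs from that of $\P^n$. Its pseudoindex is then at most $\frac{n+k}{2}$. We show that in the case of equality the cohomology ring of $X$ has two generators, and that $X$ is a Hermitian symmetric space of rank two if its minimal rational curves are smooth. No projective embedding is assumed. The proof also characterizes almost all Grassmannians and spinor varieties, as well as the Freudenthal variety.
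\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex smooth Fano variety of dimension $n$. Its {\it pseudoindex} $\iota_X$ is the least anticanonical degree of a rational curve on $X$. A large pseudoindex should force $X$ to be simple. Thus $\iota_X\geq n$ only for projective spaces and quadrics \cite{CMSB,DH}. The generalized Mukai conjecture $\rho_X(\iota_X-1)\leq n$ has recently been proved in \cite{OAI}, and the next case has been classified in \cite{Li}. Much of this work goes back to the following theorem of Wi\'sniewski and Occhetta.

\begin{theorem}[\cite{Wis,Occ}]\label{thm:WO}
If $b_2(X)\geq 2$, then $\iota_X\leq\frac{n+2}{2}$, with equality only for $\P^{n/2}\times\P^{n/2}$.
\end{theorem}

Watanabe \cite{Wat} has carried the classification for $b_2(X)\geq2$ down to $\iota_X=\frac n2$, for varieties with a birational extremal contraction. Contractions give no information when $b_2(X)=1$, and the higher Betti numbers are then the natural substitute for the Picard number. Our aim is to find the extremal varieties for each of them. We consider two conditions on a collection of rational curves:
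\begin{itemize}
\item[(a)] all the curves are smooth;
\item[(b)] some line bundle has degree one on them, and its sections define a generically finite rational map.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $X$ be an $n$-dimensional smooth Fano variety with $b_k(X)\neq b_k(\P^n)$. Then $\iota_X\leq \frac{n+k}{2}$. If equality holds, then $k$ is even, and $H^*(X)$ is generated by $c_1(X)$ and one class of degree $k$. If moreover the rational curves of degree $\iota_X$ satisfy {\rm(a)} or {\rm(b)}, then $X$ is one of the following:
\begin{enumerate}
\item $\P^m\times\P^m$, with $k=2$;
\item the Grassmannian $G(2,m)$, $m\geq5$, with $k=4$;
\item the spinor variety $OG(5,10)$, with $k=6$;
\item the Cayley plane $E_6/P_1$, with $k=8$;
\item the quadric $Q^k$, with $k\geq4$ even.
\end{enumerate}
\end{theorem}

All these varieties attain equality. Condition (a) asks neither that $-K_X$ be divisible by $\iota_X$ nor that any linear system be nonempty. It becomes automatic if $\iota_X$ is replaced by the Seshadri constant
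$$\varepsilon_X:=\inf_{x\in C\subset X}\frac{-K_X\cdot C}{{\rm mult}_x C}\leq\iota_X .$$

\begin{corollary}\label{cor:sesh}
If $b_k(X)\neq b_k(\P^n)$, then $\varepsilon_X\leq\frac{n+k}{2}$. Equality holds if and only if $(X,k)$ is as in {\rm (i)--(v)} of Theorem~\ref{thm:main}.
\end{corollary}

We deduce the classification from a result which also reaches symmetric spaces of higher rank. Let $\cM$ be a covering family of rational curves of anticanonical degree $\iota$. Write $\cM_x$ for the space of its members through a general point $x$, and $X_2$ for the closure of the locus reached from $x$ by general chains of two members. Set $\delta:=2\iota-\dim X_2$. Every class of positive degree less than $\delta$ becomes divisible by $c_1(X)$ on a resolution of $X_2$ (Lemma~\ref{lem:step}). The next theorem describes the failure of this property in degree $\delta$.

\begin{theorem}\label{thm:min}
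Let $X$ be a smooth Fano variety with $\rho_X=1$, and let $\cM$ be an unsplit minimal dominating family satisfying {\rm(a)} or {\rm(b)}. Assume that $\cM_x$ is irreducible, that $\delta<\iota$, and that some class in $H^\delta(X)$ is not divisible by $c_1(X)$ on a resolution of $X_2$.

Then $\cM_x$ is isomorphic to the variety of lines through a point of $G$, where $G$ is a Grassmannian, a spinor variety, $E_6/P_1$ or $E_7/P_7$. Moreover $X\cong G$, unless $\dim X<\dim G$ and $G$ is either $G(m,2m)$ with $m\geq4$ or $OG(m,2m)$ with $m=4^i\geq16$.
\end{theorem}

Every minuscule homogeneous variety other than a projective space or a quadric satisfies these hypotheses. One consequence concerns the value of the pseudoindex just below the bound.

\begin{theorem}\label{thm:next}
Let $X$ be an $n$-dimensional smooth Fano variety with $\rho_X=1$, $b_k(X)\neq b_k(\P^n)$ and $\iota_X=\frac{n+k-1}{2}$, where $4\leq k\leq n-2$. Assume that the rational curves of degree $\iota_X$ satisfy {\rm(a)} or {\rm(b)}. Then either two general points of $X$ are joined by a chain of two such curves, or $X$ is $G(3,6)$, $OG(6,12)$ or $E_7/P_7$.
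\end{theorem}

We have not been able to remove the alternative (a) or (b) from these theorems, nor the two exceptional series from Theorem~\ref{thm:min}. We know no example in which either restriction is needed.

The closest earlier results concern embedded varieties. They are Barth's theorem \cite{Ba}, Zak's classification of Severi and Scorza varieties \cite{Zak}, and Russo's theory of manifolds with quadratic entry loci \cite{Ru}. The induction from $X$ to $\cM_x$ follows Russo, and Lemma~\ref{lem:super} is modelled on Zak's superadditivity of secant defects. The link between chains of curves and secant varieties is due to Hwang and Kebekus \cite{HK}. Lemma~\ref{lem:disjoint} adapts an idea of Kebekus and Kov\'acs \cite{KK}, and the last step is Mok's recognition theorem \cite{Mok}. Without an embedding there are no secant lines to $X$. Our replacement is to move the two ends of a chain along a conic, keeping them conjugate under an involution, and to apply the hard Lefschetz theorem to the resulting family.

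Section~2 collects facts on rational curves and proves a Lefschetz-type lemma. In Section~3 we follow cohomology classes along chains of curves. Section~4 constructs quadrics in $\cM_x$. In Section~5 we identify first $\cM_x$ and then $X$.

\subsection*{Notation and Conventions}
The ground field is $\C$, and cohomology has complex coefficients. For rational curves we follow \cite{Kol}.
\begin{itemize}
\item $G(a,m)$ parametrizes $a$-dimensional subspaces of $\C^m$, and $OG(m,2m)$ is one family of maximal isotropic subspaces of $\C^{2m}$. We write $\P(V)$ for the space of lines in $V$.
\item A {\it minimal dominating family} is a dominating component of ${\rm RatCurves}^n(X)$ of least anticanonical degree. It is {\it unsplit} if it is proper.
\item A cohomology class is {\it decomposable} if it is a sum of products of two classes of positive degree.
\end{itemize}

\section{Preliminaries}

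In Sections~2--4, $X$ is a smooth Fano $n$-fold with $\rho_X=1$, and $\cM$ is an unsplit minimal dominating family of degree $\iota$. We call its members {\it lines}, and set $L:=c_1(X)/\iota\in H^2(X)$ and $d:=\iota-2$.

\subsection{Lines}
Let $\pi:\cU\to\cM$ be the universal $\P^1$-bundle, $q:\cU\to X$ the evaluation, $\cM_x:=q^{-1}(x)$ and $\psi:=c_1(\omega_\pi)$. By bend-and-break, two distinct points lie on finitely many lines.

We fix a dense open set $X^\circ\subset X$, to be shrunk when necessary, with the following properties \cite{Kol,Keb,Hw}. Lines meeting $X^\circ$ are free, and $q$ is smooth over $X^\circ$ of relative dimension $d$. For $x\in X^\circ$, the tangent map $\tau_x:\cM_x\to\P(T_xX)$ is a finite morphism with $\tau_x^*\cO(1)=\psi$; its image is denoted by $\cC_x$. On a general line $v\in\cM_x$, the bundle $T_X$ splits as $\cO(2)\oplus\cO(1)^{d}\oplus\cO^{n-d-1}$. The fiber $\hat T_v\subset T_xX$ of the positive part is the affine tangent space of $\cC_x$ at $\tau_x(v)$.

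On a parameter space of marked lines, $\gamma(x)$ and $\psi_x$ denote the pullbacks of $\gamma\in H^*(X)$ and of $\psi$ by the marked point $x$. By Leray--Hirsch, each $\gamma\in H^j(X)$ determines $\gamma^\flat\in H^{j-2}(\cM)$ such that $q^*\gamma-\pi^*\gamma^\flat\cdot q^*L$ comes from $\cM$. On the space $\cU\times_\cM\cU$ of lines $\ell$ with two marked points $x,y$, we have
\begin{align}
\gamma(y)-\gamma(x)&=\gamma^\flat(\ell)\,\bigl(L(y)-L(x)\bigr),\label{eq:trans}\\
L(y)-L(x)&=\psi_x+D_{xy},\label{eq:diag}
\end{align}
where $D_{xy}$ is the diagonal. For \eqref{eq:diag}, note that $L(y)-D_{xy}$ comes from the first factor, and restrict it to the diagonal.

\begin{lemma}\label{lem:psi}
\begin{enumerate}
\item The class $\psi$ is ample on $\cM_x$ for every $x\in X$.
\item Let $x\in X^\circ$ and $j\geq1$. If $\ch_j(\cM_x)$ is not divisible by $\psi$, then $\ch_{j+1}(X)$ is indecomposable.
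\end{enumerate}
\end{lemma}

\begin{proof}
With $x$ fixed, \eqref{eq:diag} gives $L(y)^2=\psi_xL(y)$. For a subvariety $V\subset\cM_x$, the number $\psi^{\dim V}\cdot V$ is therefore the top self-intersection of $L(y)$ on the $\P^1$-bundle over $V$. This is positive by bend-and-break, so Nakai's criterion gives (i). The same relation gives $(\gamma\gamma')^\flat=\psi\gamma^\flat\gamma'^\flat$ on $\cM_x$ for classes of positive degree. Since $\ch_j(\cM_x)\equiv\ch_{j+1}(X)^\flat$ modulo $\psi$ by \cite[Proposition~1.3]{AC}, (ii) follows.
\end{proof}

\subsection{Chains of lines}\label{ss:chains}
Fix a general point $x$ and put $X_0:=\{x\}$. Given $X_s$, choose a component $V_s$ of $q^{-1}(X_s)$ dominating $X_s$, and let $X_{s+1}\supset X_s$ be the union of the corresponding lines. The variety $V_s\times_\cM\cU$ parametrizes triples $(z,\ell,y)$ with $z\in X_s$ and $y\in X_{s+1}$. It has dimension $\dim X_s+\iota-1$, and it maps generically finitely to $X\times X$. Its general fiber over $X_{s+1}$ has dimension
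\begin{equation}\label{eq:e}
e_{s+1}:=\dim X_s+\iota-1-\dim X_{s+1}.
\end{equation}
In particular $e_1=0$ and $\dim X_1=\iota-1$.

We always choose the $V_s$ so that the $X_s$ increase strictly until they reach $X$. This is possible by Nadel's argument (see \cite[IV.4]{Kol}). Indeed, if $X_s$ cannot be enlarged, it is the smallest closed set that contains $x$ and every line meeting it in a point of $X^\circ$. These sets are the fibers of a rational map contracting general lines. A general line avoids the indeterminacy locus, so the map is constant because $\rho_X=1$.

Suppose now that $\cM_x$ is irreducible, so that no choices are involved. Then $\delta=e_2+2$. The sections of $T_X$ on a general line $v\in\cM_z$ that vanish at a given point $y\neq z$ take at $z$ exactly the values in $\hat T_v$. Generic smoothness therefore gives
\begin{equation}\label{eq:tangent}
e_{s+1}=\dim\bigl(T_zX_s\cap\hat T_v\bigr)\qquad(z\in X_s,\ v\in\cM_z\text{ general}).
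\end{equation}
Likewise $T_zX_s\supset\hat T_{v}$ when $v$ is the last line of a general chain from $x$ to $z$.

Let $\cD$ be the space of chains $(x,\ell,z,\ell',y)$, with marked points $x,z$ on $\ell$ and $z,y$ on $\ell'$. The open set $\cD^\circ$ where $x,y\in X^\circ$ is smooth over $X$ via $z$, hence irreducible. By \eqref{eq:tangent}, for general $z$ and general $v,v'\in\cM_z$,
\begin{equation}\label{eq:terr}
\dim(\hat T_v\cap\hat T_{v'})=\delta-2,\qquad\dim(\hat T_v+\hat T_{v'})=2\iota-\delta .
\end{equation}
Let $I_1\subset X\times X$ be the set of pairs lying on a line, and $I_2$ the closure of the set of ends of chains in $\cD^\circ$. Their dimensions are $n+\iota-1$ and $n+2\iota-\delta$.

When $\delta<\iota$, we fix a smooth dense open set $\Omega\subset I_2\setminus I_1$, contained in $X^\circ\times X^\circ$, over which $\cD^\circ$ is smooth. The fiber $\Delta_{xy}$ over $(x,y)\in\Omega$ is smooth and projective of dimension $\delta-2$. The map $z:\Delta_{xy}\to X$ is finite, so $\psi_x=\psi_y=L(z)$ is ample on $\Delta_{xy}$.

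\subsection{A Lefschetz-type lemma}
We use the decomposition theorem, the relative hard Lefschetz theorem and the global invariant cycle theorem \cite{BBD,dCM}. In particular, if a smooth projective variety $W$ surjects onto $\Gamma$, then $\IC_\Gamma[-\dim\Gamma]$ is a direct summand of the direct image of $\C_W$. The projection induces an $H^*(\Gamma)$-linear map $H^*(W)\to IH^*(\Gamma)$ sending $1$ to $1$.

\begin{lemma}\label{lem:lef}
Let $W$ and $B$ be smooth projective varieties, and $(z,g):W\to X\times B$ a morphism with $g$ surjective. Let $\Gamma$ be its image and $e:=\dim\Gamma-\dim B$. Let $J\subset H^*(B)$ be a homogeneous ideal, and suppose that
$$g^*a\equiv u\,L(z)\pmod{g^*J},\qquad a\in H^{i+2}(B),\ u\in H^i(W).$$
If $i<e$, or if $i=e$ and $u$ vanishes on a general fiber of $g$, then $a\in J$.
\end{lemma}

\begin{proof}
We project the relation to $IH^*(\Gamma)$. Let $P$ be the direct image of $\IC_\Gamma$ on $B$, with perverse cohomology sheaves $P^m$. Then $u\in H^{i-e-\dim B}(B,P)$, and $L(z)$ is ample relative to $\Gamma\to B$.

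The complex ${}^p\tau_{\geq0}P$ has no cohomology sheaves in degrees below $-\dim B$. Its cohomology sheaf in degree $-\dim B$ has no nonzero section supported on a proper subvariety. Our hypothesis therefore shows that $u$ lifts to the cohomology of ${}^p\tau_{\leq-1}P$. Consider
$$(1,L(z)):\ \C_B[\dim\Gamma]\oplus({}^p\tau_{\leq-1}P)[-2]\longrightarrow P .$$
By relative hard Lefschetz, the second component is injective on all perverse cohomology sheaves. The first maps the simple object $\C_B[\dim B]$ nontrivially to $P^{-e}$, while $P^{-e-2}$ vanishes on a dense open set. So the whole morphism is injective on perverse cohomology.

Now $P\cong\bigoplus P^m[-m]$ with each $P^m$ semisimple. By adding complements to the images, we extend our morphism to an isomorphism. Hence there is $R:P\to\C_B[\dim\Gamma]$ which is the identity on the first summand and zero on the second. On cohomology $R$ is $H^*(B)$-linear, with $R(1)=1$ and $R(uL(z))=0$. Applying it to the relation gives $a\in J$.
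\end{proof}

\section{Cohomology along chains}

Let $J\subset H^*(X)$ be a homogeneous ideal. We say that {\it $\gamma\in J$ on $X_s$} if the pullback of $\gamma$ lies in $J\cdot H^*(Z)$, where $Z$ is a smooth projective variety surjecting onto $X_s$. By the projection formula this does not depend on $Z$. Choose resolutions $Z_s$ of the $X_s$, and a resolution $W_{s+1}$ of $V_s\times_\cM\cU$ that maps to $Z_s$ and to $Z_{s+1}$.

\begin{lemma}\label{lem:step}
Assume that $L\in J$, and let $\gamma\in H^j(X)$ lie in $J$ on $X_s$. Then there is $u_\gamma\in H^{j-2}(W_{s+1})$ with $\gamma(y)\equiv u_\gamma L(z)$ modulo $J(y)$. For any such $u_\gamma$ the following hold.
\begin{enumerate}
\item If $j-2<e_{s+1}$, or if $j-2=e_{s+1}$ and $u_\gamma$ vanishes on a general fiber of $W_{s+1}\to Z_{s+1}$, then $\gamma\in J$ on $X_{s+1}$.
\item If $u_\gamma$ does not vanish on that fiber, then every class that lies in $J$ on $X_s$ lies in $J+(\gamma)$ on $X_{s+1}$.
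\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:trans}, every $\beta\in H^*(X)$ satisfies $\beta(y)\equiv\beta(z)$ modulo $L(y)$ and $L(z)$. Applied to $\gamma$ and to generators of $J$, this gives $u_\gamma$. Part (i) is Lemma~\ref{lem:lef}.

For (ii), let $\gamma'$ be another homogeneous class lying in $J$ on $X_s$. Eliminating $L(z)$, we get
\begin{equation}\label{eq:det}
u_\gamma\,\gamma'(y)\equiv\pm u_{\gamma'}\,\gamma(y)\pmod{J(y)}.
\end{equation}
By the global invariant cycle theorem and semisimplicity of monodromy, the intersection form of a general fiber is nondegenerate on the image of $H^*(W_{s+1})$. So there is a class $u'$ such that $u'u_\gamma$ pushes forward to a nonzero constant on $Z_{s+1}$. Multiply \eqref{eq:det} by $u'$ and push forward.
\end{proof}

\begin{proposition}\label{prop:coh}
Let $\alpha\in H^k(X)$ with $k>0$.
\begin{enumerate}
\item If $\alpha\notin(L)$ on $X$, then $k\geq2\iota-n$. If equality holds, then $X_2=X$.
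\item Suppose that $k=e_2+2$ and $\alpha\notin(L)$ on $X_2$. Then $u:=\alpha^\flat(\ell)-\alpha^\flat(\ell')$ is nonzero on the space of chains $(x,\ell,z,\ell',y)$ ending at a general $y\in X_2$. Every class of positive degree lies in $(L,\alpha)$ on $X_2$, and $k$ is even.
\end{enumerate}
\end{proposition}

\begin{proof}
On the $\P^1$-bundle over $V_0\subset\cM_x$, every class of positive degree satisfies $\gamma(z)=\gamma^\flat(\ell)L(z)$. Thus it lies in $(L)$ on $X_1$. For $s\geq1$, \eqref{eq:e} gives $e_{s+1}\geq2\iota-2-n$, with equality only if $s=1$ and $X_2=X$. So (i) follows from repeated use of Lemma~\ref{lem:step}~(i).

For (ii) we use this $\P^1$-bundle in place of $Z_1$. Then we may take $u_\alpha=u$, and the first two assertions follow from Lemma~\ref{lem:step}. To prove the last, replace $\alpha$ by a Hodge component that is not in $(L)$ on $X_2$. Then $\bar\alpha$ is congruent to a constant multiple of $\alpha$ modulo $L$ on $Z_2$. If $k$ were odd, the two classes would have different Hodge types. Then $\bar\alpha$, and hence $\alpha$, would lie in $(L)$ on $X_2$.
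\end{proof}

\section{Quadrics in the variety of minimal rational tangents}

In this section we assume the hypotheses of Theorem~\ref{thm:min}. Fix $\alpha\in H^\delta(X)$ with $\alpha\notin(L)$ on $X_2$. By Proposition~\ref{prop:coh} and $\rho_X=1$, the number $\delta$ is even and at least $4$, and
\begin{equation}\label{eq:u}
u=\alpha^\flat(\ell)-\alpha^\flat(\ell')\neq0\ \text{ in }H^{\delta-2}(\Delta_{xy}),\qquad(x,y)\in\Omega .
\end{equation}
By \eqref{eq:trans} we have $uL(z)=0$ on $\Delta_{xy}$. Since $L(z)$ is ample and $\delta/2\leq\delta-2$, we obtain the following.

\begin{remark}\label{rem:prim}
If $\alpha^\flat(\ell)$ and $\alpha^\flat(\ell')$ are both multiples of $L(z)^{\delta/2-1}$ on a component of $\Delta_{xy}$, then $u=0$ on that component. In particular $b_{\delta-2}(\cM_x)\geq2$.
\end{remark}

\subsection{Two lines through a general point}

\begin{lemma}\label{lem:disjoint}
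The lines through a general point $x$ are smooth. Two distinct ones have distinct tangent directions at $x$ and meet nowhere else.
\end{lemma}

\begin{proof}
In case (b), the given rational map is an analytic embedding near $x$. So it maps each line through $x$ isomorphically onto a projective line, and distinct lines have distinct images. The lemma follows.

In case (a), the assertion on tangent directions is \cite[Theorem~1.3]{KK}. Suppose that two distinct lines through a general point $x$ meet at $z\neq x$. They give a point of $\cD^\circ$ over $(x,x)$, where the fiber has dimension at least $\delta-2\geq2$. So such configurations form an irreducible family of dimension at least $n+2$, with $x$ general.

Since lines are smooth, $\cU\times_\cM\cU$ maps to the blow-up of the diagonal of $X\times X$, and the exceptional divisor pulls back to $D_{xz}$. We take the closure of our family in the fiber square over this blow-up. On the closure, $\ell$ and $\ell'$ share the length two subscheme $x+z$ of $X$.

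Add a marked point $w\in\ell$, and consider the general fiber of the map to $X$ given by $w$. Let $Z$ be a component of it containing a point where $w=x\neq z$. Then $\dim Z\geq3$, and $w\notin\ell'$ at a general point of $Z$. On $Z$ put $D=D_{xz}$, $E_1=D_{xw}$ and $E_2=D_{zw}$. From \eqref{eq:diag} and $L(w)=0$ we get
\begin{equation}\label{eq:D}
D=L(z)+E_1=L(x)+E_2 .
\end{equation}
The map $(x,z):Z\to X\times X$ is quasi-finite off $D$ and contracts $E_1\cap E_2$ to a point. Cut $Z$ by pullbacks of general very ample divisors, and resolve. We obtain a smooth surface $S$ which meets $E_1$ and avoids $E_1\cap E_2$. On $S$, the divisor $D$ is disjoint from $E_1$ and $E_2$, so it is nef and big by \eqref{eq:D}. Hence $D$ is connected, and it remains so on every connected finite \'etale cover of $S$.

Let $P,P'\to S$ be the $\P^1$-bundles given by $\ell$ and $\ell'$. They share the divisor $Y=x+z$, which consists of two copies of $S$ glued along $D$. The line bundle $A:=\cO_P(z)|_Y\otimes\cO_{P'}(-z)|_Y$ is trivial on the section $x$. On both $P$ and $P'$, the pullback of $-K_X$ differs from $\iota z$ by a pullback from $S$. So $A^{\otimes\iota}$ comes from $S$, and is therefore trivial.

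Thus $A$ is induced by a $\mu_\iota$-torsor on $Y$. After a finite \'etale cover of $S$, this torsor is trivial on both copies of $S$. As $D$ is connected, it is then trivial on $Y$, and so is $A$. The sheaves $\cO_P(z)$ and $\cO_P(z)|_Y$ have the same direct image on $S$, and likewise for $P'$. We obtain an $S$-isomorphism $\varphi:P\to P'$ that is the identity on $Y$.

The classes $L$ and $\varphi^*L$ on $P$ agree on the fibers and on the section $x$, so they are equal. Therefore $L(\varphi(w))=L(w)=0$, and $\varphi(w):S\to X$ is constant. Along $E_1$ its value is $w$. So $w\in\ell'$ everywhere on $S$, a contradiction.
\end{proof}

\subsection{Conics}
We smooth a general chain $\ell\cup\ell'$, and let $\cH$ be the resulting component of ${\rm Hom}(\P^1,X)$. It has dimension $n+2\iota$.

\begin{lemma}\label{lem:conic}
A general $f\in\cH$ has the following properties.
\begin{enumerate}
\item $f^*T_X$ is the sum of $\cO(2)^{\delta}$ and line bundles of degree $0$ or $1$.
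\item The pair $(f(t),f(-t))$ lies in $\Omega$ for general $t$, and outside $I_1$ for all $t\neq0,\infty$.
\item The points $f(0)$ and $f(\infty)$ are general, and the tangent directions of $f$ there are not those of lines.
\end{enumerate}
Moreover, the tangent directions of general members of $\cH$ sweep out a subvariety of $\P(T_X)$ of dimension $n+2\iota-\delta-1$.
\end{lemma}

\begin{proof}
We first show that two points on a member of $\cH$ form a pair in $I_2$. Near $\Delta_{xy}$, the space of two-pointed stable maps is smooth and contains $\cD^\circ$ as its boundary divisor. By \eqref{eq:diag}, the normal bundle $T_z\ell\otimes T_z\ell'$ of this divisor has the ample class $2L(z)$ on $\Delta_{xy}$. Suppose that a local function vanishing on $I_2$ pulled back to a nonzero function. For general $(x,y)$, its leading term along $\cD^\circ$ would be a nonzero section of a negative power of this normal bundle on $\Delta_{xy}$. This is impossible.

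So evaluation at two points maps $\cH$ dominantly to $I_2$, and $h^0(f^*T_X(-2))=\delta$.

Since $\delta<\iota$, \eqref{eq:terr} shows that $\cC_z$ is not linear. So in a general chain, the direction of either line at $z$ is not in the positive part of $T_X$ along the other. The normal bundle of the chain thus has summands of degree $0$ or $1$ on each component. It has no nonzero section vanishing twice at $x$ and once at $y$. By semicontinuity, the normal bundle of $f$ has no summand of degree $\geq3$. As $f$ is free, (i) follows.

On the open set of $\cH$ where (i) holds, the evaluation at two distinct points and the first jet at one point both have fibers of dimension $\delta$. The preimage of $I_1$ therefore has codimension at least $\iota+1-\delta\geq2$, which gives (ii). The remaining assertions follow by counting dimensions.
\end{proof}

\subsection{Construction of the quadrics}
For general $f$, let $\Pi_t\cong\P^{\delta-1}$ be the linear subspace of $\P(T_{f(t)}X)$ given by $\cO(2)^\delta$. It contains the tangent direction of $f$.

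\begin{proposition}\label{prop:span}
Let $t$ be general, $x=f(t)$ and $y=f(-t)$. There is a component of $\Delta_{xy}$ on which $u\neq0$, and on which $\tau_x(\ell)\in\Pi_t$ and $\tau_y(\ell')\in\Pi_{-t}$.
\end{proposition}

\begin{proof}
The varieties $\Delta_{f(t)f(-t)}$ form a smooth projective family over a dense open set $B^\circ\subset\P^1$. Let $W^\circ$ be a component of its total space on whose fibers $u\neq0$. Let $\widehat W$ be a smooth projective compactification of $W^\circ$ mapping to $\P^1\times\cD$. Let $W$ be the Stein factorization of
$$\widehat W\to\P^1\times\cU\times\cU,\qquad (t,x,\ell,z,\ell',y)\mapsto\bigl(t,(\ell,x),(\ell',y)\bigr).$$
Then $W$ is normal of dimension $\delta-1$, and its part over $B^\circ$ is $W^\circ$. Write $F$ for the class of a fiber over $\P^1$. Both $u$ and the line bundle
$$\eta:=(\psi_x+2F)+(\psi_y+2F)$$
are defined on $W$.

{\it Step 1: $u\eta=0$ on $\widehat W$.} The maps $x$ and $y$ factor through $\P^1$. So $\alpha(x)=\alpha(y)=0$ and $L(x)=L(y)=2F$. By \eqref{eq:trans} and \eqref{eq:diag},
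\begin{equation}\label{eq:kill}
0=\alpha(y)-\alpha(x)=u\,(L(z)-2F)=u\,(\psi_x+D_{xz}).
\end{equation}
By Lemma~\ref{lem:conic}~(ii), the divisor $D_{xz}$ is supported in the fibers $F_0$ and $F_\infty$.

Let $E\subset F_0$ be a prime divisor along which $\ell\neq\ell'$. Both lines pass through the general point $f(0)$. By Lemma~\ref{lem:disjoint}, we have $x=z=y$ along $E$, and the two tangent directions are distinct. Near a general point of $E$, in local coordinates on $X$, write
$$z-x=\sigma v,\qquad z-y=\sigma'v',\qquad y-x=t\,p .$$
Here $\sigma$ and $\sigma'$ are equations of $D_{xz}$ and $D_{yz}$. The vector-valued functions $v,v',p$ restrict on $E$ to nonzero tangent vectors of $\ell$, $\ell'$ and $f$. We have $\sigma v-\sigma'v'=tp$. Since $v$ and $v'$ are independent, $\sigma/t$ and $\sigma'/t$ are holomorphic. They are units because $p$ is proportional to neither $v$ nor $v'$.

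So $E$ has the same multiplicity in $D_{xz}$ as in $F_0$, and the same holds over $\infty$. Consequently $F_0+F_\infty-D_{xz}$ is supported where $\ell=\ell'$, and there $u$ restricts to zero. Now \eqref{eq:kill} gives $u(\psi_x+2F)=0$. By symmetry $u(\psi_y+2F)=0$.

{\it Step 2: $\eta$ is semiample.} By Lemma~\ref{lem:conic}~(i), the bundle $f^*\Omega_X(2)$ is globally generated. Its pullback maps to the line bundle $\psi_x+2F$, surjectively over $B^\circ$. So $\psi_x+2F$, and similarly $\psi_y+2F$, has no base point on $W^\circ$. By Lemma~\ref{lem:psi}, $\eta$ is ample on each fiber over $\P^1$, hence on its own base locus. It is semiample by the Zariski--Fujita theorem \cite[Remark~2.1.32]{Laz}.

Let $\phi:W\to\overline W$ be the associated morphism. Its fibers are finite over $\P^1$. Thus they have dimension at most one, and they meet $W\setminus W^\circ$ in finite sets.

{\it Step 3: $\phi$ is not generically finite.} Suppose that it is. We claim that $R\phi_*\IC_W$ is perverse. The cohomology sheaves of $\IC_W$ other than the lowest are supported on $W\setminus W^\circ$, where $\phi$ is finite. The lowest one is constant. Its higher direct images $R^1\phi_*\C$ and $R^2\phi_*\C$ are supported in codimension at least two, and the others vanish. This gives the support condition, and self-duality gives the claim.

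The hard Lefschetz theorem for this pure perverse sheaf on $\overline W$ says that $\eta:IH^{\delta-2}(W)\to IH^{\delta}(W)$ is injective. By Step~1, $u\eta=0$ in $IH^*(W)$. Hence $u=0$ in $IH^*(W)$, and so on $W^\circ$. This contradicts the choice of $W^\circ$.

{\it Step 4.} Thus $W$ is covered by curves $R$ that dominate $\P^1$ and satisfy $\eta\cdot R=0$. By Step~2, both summands of $\eta$ have nonnegative degree on $R$, so both have degree zero. On the normalization of $R$, the line bundle $T_x\ell$ therefore has the same degree as the pullback of $\cO(2)$. Its map to the pullback of $f^*T_X$ must factor through $\cO(2)^\delta$. The same holds for $T_y\ell'$, and the proposition follows by continuity.
\end{proof}

\begin{proposition}\label{prop:quadric}
For general $x$, two general points of $\cC_x$ lie on an irreducible quadric $Q\subset\cC_x$ of dimension $\delta-2$. The line joining them is not contained in $Q$.
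\end{proposition}

\begin{proof}
Take the component given by Proposition~\ref{prop:span}. Its images under $\tau_x$ and $\tau_y$ have dimension $\delta-2$, so they are hypersurfaces in $\Pi_t$ and $\Pi_{-t}$. By Lemma~\ref{lem:disjoint}, the tangent maps are homeomorphisms onto their images. If both hypersurfaces were linear, Remark~\ref{rem:prim} would give $u=0$.

So for a general tangent direction $p\in\P(T_xX)$ of a member of $\cH$, there are a $(\delta-1)$-plane $\Pi\ni p$ and an irreducible hypersurface $Q\subset\Pi\cap\cC_x$ with $\deg Q\geq2$. In particular $p$ lies on the secant variety of $\cC_x$. By Terracini's lemma and \eqref{eq:terr}, this secant variety has dimension $2\iota-\delta-1$. By Lemma~\ref{lem:conic}, $p$ is a general point of it.

The secant lines through $p$ thus form a family of pure dimension $\delta-2$, each component of which contains general secant lines of $\cC_x$. The lines in $\Pi$ through $p$ form one such component. Since $2\iota-\delta-1\geq d+2$, the variety $\cC_x$ has codimension at least two in its span. By the trisecant lemma, a general secant line meets it in exactly two points. Hence $\deg Q=2$.
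\end{proof}

\section{Proof of the main theorems}

We prove Theorems~\ref{thm:main} and~\ref{thm:min} together by induction. Theorem~\ref{thm:min} for $\delta$ uses Theorem~\ref{thm:main} for $k=\delta-2$, and Theorem~\ref{thm:main} for $k$ uses Theorem~\ref{thm:min} for $\delta=k$. In the first two subsections we keep the assumptions of Section~4 and put $N:=\cM_x$ for general $x$.

\subsection{The lines through a general point}

\begin{proposition}\label{prop:N}
The variety $N$ appears in the following table, and $\psi$ is its minimal ample class.
$$
\begin{array}{c|c|c|c}
N&\delta&G&r\\ \hline
\P^a\times\P^b\ \ (1\leq a\leq b,\ b\geq2)&4&G(a+1,a+b+2)&a+1\\
G(2,m)\ \ (m\geq5)&6&OG(m,2m)&\lfloor m/2\rfloor\\
OG(5,10)&8&E_6/P_1&2\\
E_6/P_1&10&E_7/P_7&3
\end{array}
$$
\end{proposition}

\begin{proof}
The quadrics of Proposition~\ref{prop:quadric} are normal and $\tau_x$ is injective, so they lift to $N$. Their plane sections through two general points $v,v'$ give a $(\delta-3)$-dimensional family of smooth conics $C$. These conics are very free, and their deformations through $v,v'$ have dimension $-K_N\cdot C-d-1$. Hence
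$$-K_N\cdot C\geq d+\delta-2 .$$
As $\delta\geq4$, one of the plane sections is a pair of lines $R\ni v$ and $R'\ni v'$. They have $\psi$-degree one, so they belong to unsplit covering families. These families connect $N$, so $[R]$ and $[R']$ span $N_1(N)$ \cite[IV.3.13]{Kol}.

Suppose that the two classes are independent. The loci of the two families through a general point have dimensions $-K_N\cdot R-1$ and $-K_N\cdot R'-1$, and their intersection is finite. So $-K_N\cdot C\leq d+2$. Thus $\delta=4$ and equality holds. By \cite[Theorem~1.1]{Occ}, a projective manifold with numerically independent unsplit covering families of degrees $n_i+1$, where $\sum n_i$ is its dimension, is $\prod\P^{n_i}$. This gives the first row, since $d>\delta-2$.

Otherwise $N$ is Fano with $\rho_N=1$ and $2\iota_N\geq d+\delta-2$. It satisfies (b) with the line bundle $\psi$, and $b_{\delta-2}(N)\geq2$ by Remark~\ref{rem:prim}. We apply Theorem~\ref{thm:main} to $N$. The quadric $Q^{\delta-2}$ is excluded by $d>\delta-2$, which leaves the last three rows.
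\end{proof}

\subsection{The dimension of $X$}
Put $E:=H^0(N,\psi)^\vee$ and $\lambda:=\delta-2$. In each row, $N\subset\P(E)$ is the variety of minimal rational tangents of the Hermitian symmetric space $G$ of rank $r$, and
\begin{equation}\label{eq:dimG}
\dim G=\dim E=\sum_{s=1}^r\bigl(\iota-1-(s-1)\lambda\bigr).
\end{equation}

\begin{lemma}\label{lem:mok}
The linear map $E\to T_xX$ inducing $\tau_x$ is surjective. If $n\geq\dim G$, then $X\cong G$.
\end{lemma}

\begin{proof}
The tangent lines of $N$ span $\wedge^2E$. Indeed, this representation is irreducible in the last three rows. In the first row, its two summands contain the lines of the two rulings.

The distribution spanned by the $\cC_x$ is therefore integrable \cite[Proposition~2.4]{Hw}. Since $\rho_X=1$, it equals $T_X$ \cite[Proposition~2.2]{Hw}. If $n\geq\dim G$, then $\cC_x$ is projectively equivalent to $N\subset\P(E)$. By \cite[Main Theorem]{Mok}, a Fano manifold of Picard number one with this variety of minimal rational tangents at a general point is $G$.
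\end{proof}

It remains to exclude that $\cC_x$ is a proper projection of $N$.

\begin{lemma}\label{lem:super}
In the first two rows, if $s\geq2$ and $X_s\neq X$, then $e_{s+1}\geq e_s+\lambda$.
\end{lemma}

\begin{proof}
Let $z\in X_s$ be general, and let $V\subsetneq E$ be the preimage of $T_zX_s$. The last lines of general chains from $x$ to $z$ form a subset $\Sigma\subset\cM_z\cong N$ of dimension $e_s$. The space $V$ contains the affine tangent spaces of $N$ along $\Sigma$. By \eqref{eq:tangent}, $e_{s+1}$ is the dimension of the intersection of $V$ with a general affine tangent space of $N$.

Let $E=A\otimes B$, and let $A'$ and $B'$ be the spans of the two projections of $\Sigma$. Then $V\supset A'\otimes B+A\otimes B'$, so both are proper subspaces. The intersection of $V$ with the tangent space at a general point $a_0\otimes b_0$ contains $(A'\otimes b_0)\oplus(a_0\otimes B')$. Hence $e_{s+1}\geq\dim A'+\dim B'\geq e_s+2$.

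Let $E=\wedge^2\C^m$, and let $A'$ be the span of the planes in $\Sigma$. Then $V\supset A'\wedge\C^m$, so $\dim A'\leq m-2$. The intersection of $V$ with the tangent space at a general plane $A_0$ contains $A'\wedge A_0$. Hence $e_{s+1}\geq2\dim A'\geq e_s+4$.
\end{proof}

Set $\gamma_1:=L$, $\gamma_2:=\alpha$, and $\gamma_s:=\ch_{(s-1)\lambda/2+1}(X)$ for $3\leq s\leq r$. Thus $\deg\gamma_s=(s-1)\lambda+2$.

\begin{lemma}\label{lem:ch}
For $3\leq s\leq r$, the class $\gamma_s$ is indecomposable, except possibly when $N=\P^a\times\P^a$ and $s$ is even, or when $N=G(2,4^{s-1})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:psi}, it suffices to compute $\ch(N)$ in $H^*(N)/(\psi)$.

For $\P^a\times\P^b$ this ring is $\C[t]/(t^{a+1})$, and $i!\ch_i=\bigl(a+1+(-1)^i(b+1)\bigr)t^i$.

For $G(2,m)$, let $\pm t$ be the Chern roots of the tautological bundle. The ring is $\C[t^2]/(t^{2r})$, and $\ch=m(e^t+e^{-t})-(e^t+e^{-t})^2$. So $(2i)!\ch_{2i}=2(m-4^i)t^{2i}$.

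For $E_6/P_1$, hard Lefschetz shows that the ring is one-dimensional in codimensions $0,4,8$ and zero otherwise. It is generated by the invariants of the Weyl group of $D_5$. So if $10+v_4+v_8$ is the Chern character of the homogeneous orthogonal bundle $\mathcal V$ of rank ten, then $v_4$ and $v_8$ generate it.

The branching $27=1+16+10$ gives $\ch_8(N)=-v_8$. The branching $78=1+45+16+\overline{16}$ then gives $\ch_8(\wedge^2\mathcal V)=2v_8$. On the other hand, $2\ch_8(\wedge^2\mathcal V)=20v_8+v_4^2-2^8v_8$. So $v_4^2=240v_8$. Hence $v_8$ spans the part of codimension $8$, and $\ch_8(N)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
By Proposition~\ref{prop:N} and Lemma~\ref{lem:mok}, it suffices to show that $n\geq\dim G$ outside the two exceptional series. There, Lemma~\ref{lem:ch} shows that $\gamma_3,\dots,\gamma_r$ are indecomposable. Put $J_s:=(\gamma_1,\dots,\gamma_s)$. By Proposition~\ref{prop:coh}, every class of positive degree lies in $J_2$ on $X_2$.

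In the third row, $\dim X_2=16=\dim G$. In the fourth row, $\dim X_2=26$, and $X_2\neq X$ because $\gamma_3$ is indecomposable. So $n\geq27$.

In the first two rows we prove, for $2\leq s\leq r$, that $e_s=(s-1)\lambda$ and that every class of positive degree lies in $J_s$ on $X_s$. This holds for $s=2$. Assume it for some $s<r$. Since $\gamma_{s+1}\notin J_s$ on $X$, we have $X_s\neq X$. By Lemma~\ref{lem:super},
$$\deg\gamma_{s+1}-2=s\lambda\leq e_{s+1}<e_{s+2}<\cdots$$
until the chain loci reach $X$. Suppose that $e_{s+1}>s\lambda$, or that $u_{\gamma_{s+1}}$ vanishes on the general fiber. Then repeated use of Lemma~\ref{lem:step}~(i) gives $\gamma_{s+1}\in J_s$ on $X$, which is false. So $e_{s+1}=s\lambda$, and Lemma~\ref{lem:step}~(ii) completes the induction.

Finally, \eqref{eq:e} and \eqref{eq:dimG} give $n\geq\dim X_r=\dim G$.
\end{proof}

\begin{corollary}\label{cor:small}
Under the hypotheses of Theorem~\ref{thm:min}, if $X_2=X$, then $X$ is $G(2,m)$, $OG(5,10)$ or $E_6/P_1$. If $X_2$ is a divisor, then $X$ is $G(3,6)$, $OG(6,12)$ or $E_7/P_7$.
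\end{corollary}

\begin{proof}
If $X_2$ is a divisor, then $X_3=X$ and $e_3=\iota-2$. In both cases, Proposition~\ref{prop:coh} and Lemma~\ref{lem:step} show that all classes of degree $j$ with $\delta<j<\iota$ are decomposable.

This excludes the exceptional series. For $N=\P^a\times\P^a$ with $a\geq3$, the class $\gamma_3$ is indecomposable of degree $6<\iota$. For $N=G(2,m)$ with $m\geq16$, one of $\gamma_3,\gamma_4$ is indecomposable, of degree at most $14<\iota$. So $X\cong G$. The codimension of $X_2$ is the sum of the terms with $s\geq3$ in \eqref{eq:dimG}, and the two lists follow.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may take $k$ to be the least degree with $b_k(X)\neq b_k(\P^n)$, and assume that $2\iota_X\geq n+k$. The case $k=2$ is Theorem~\ref{thm:WO}. So let $k\geq3$. Then $\rho_X=1$, and some $\alpha\in H^k(X)$ is not divisible by $c_1(X)$.

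A minimal dominating family $\cM$ has degree $\iota\leq n+1<2\iota_X$, so it is unsplit. Proposition~\ref{prop:coh}~(i) gives $k\geq2\iota-n\geq2\iota_X-n$. Hence $\iota=\iota_X=\frac{n+k}2$ and $X_2=X$. By Proposition~\ref{prop:coh}~(ii), $k$ is even and $H^*(X)$ is generated by $L$ and $\alpha$.

Now assume (a) or (b). If $\iota_X\geq n$, then $X$ is a quadric by \cite{CMSB,DH}, and $k=n$. Otherwise $k<\iota$. The map $\tau_x$ is injective, by \cite[Theorem~1.3]{KK} or by the first paragraph of the proof of Lemma~\ref{lem:disjoint}. Since $2d\geq n-1$, the images of any two components of $\cM_x$ meet, so $\cM_x$ is irreducible. Thus the hypotheses of Theorem~\ref{thm:min} hold with $\delta=k$, and Corollary~\ref{cor:small} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sesh}]
We have $\varepsilon_X\leq\iota_X\leq\frac{n+k}{2}$. In the case of equality, a curve of degree $\iota_X$ has multiplicity one at every point, so (a) holds. Conversely, on each variety in the list, $-K_X$ is $\iota_X$ times a very ample divisor. So $\varepsilon_X=\iota_X$.
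\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:next}]
As above, a minimal dominating family is unsplit, and there is $\alpha\notin(L)$ with $0<\deg\alpha\leq k$. Proposition~\ref{prop:coh}~(i) gives $\iota=\iota_X$. We have $\iota>k$ and $2d\geq n-1$, so $\cM_x$ is again irreducible.

Suppose that $X_2\neq X$. Then $\deg\alpha=k$. By \eqref{eq:e}, $e_2\geq k-2$, with equality exactly when $X_2$ is a divisor. By \eqref{eq:tangent} and \eqref{eq:terr}, $e_s\geq e_2$ for all $s\geq2$. Since $\alpha\notin(L)$ on $X$, Lemma~\ref{lem:step} forces $e_2=k-2$.

So $X_2$ is a divisor, $\delta=k$, and $e_3=\iota-2>k-2$. By Lemma~\ref{lem:step} again, $\alpha\notin(L)$ on $X_2$. Corollary~\ref{cor:small} completes the proof.
\end{proof}

\end{document}
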